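\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\sH}{\mathsf H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\se}{\mathsf e}
\newcommand{\sy}{\mathsf y}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Boltzmann shocks under large perturbations]{Hydrodynamic Limit of the Boltzmann Equation toward Generic Riemann Solutions under Large Perturbations}
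\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{76P05, 35Q20, 35L67}
\keywords{Boltzmann equation, hydrodynamic limit, shock, relative entropy, large perturbation}

\begin{document}

\begin{abstract}
We prove that weak shock profiles of the one-dimensional hard-sphere Boltzmann equation are stable, up to a shift, under perturbations of arbitrary size. The estimate is uniform in time and in the Knudsen number. It holds for every solution whose density, velocity and temperature remain in a fixed compact set, provided the shock is weak in terms of that set, and it requires no smallness or regularity of the perturbation. In this class we obtain the hydrodynamic limit toward Riemann solutions made of weak shocks and of rarefaction waves and contact discontinuities of any strength. The initial data may converge in relative entropy at any rate, and a stability estimate holds for data that do not converge. When the initial relative entropy with respect to a shock profile is at most $K$ times the Knudsen number, with $K$ arbitrary and the shock weak in terms of $K$, the bounds on the macroscopic fields are proved rather than assumed.
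\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and the main theorem}

The planar motion of a dilute gas of hard spheres is governed by the Boltzmann equation
\begin{equation}\label{BE}
\partial_tf+\xi_1\partial_xf=\frac1\kappa Q(f,f),\qquad x\in\R,\ \xi\in\R^3,
\end{equation}
where $\kappa$ is the Knudsen number. As $\kappa\to0$, the solution is expected to approach a Maxwellian
\[
M[U]=\rho\,(2\pi\theta)^{-3/2}e^{-|\xi-u|^2/(2\theta)},\qquad U=(\rho,u,\theta),
\]
whose fields solve the compressible Euler system with pressure $p=\rho\theta$ and internal energy $3\theta/2$.

For smooth Euler flows this was proved by Nishida \cite{Ni} and Caflisch \cite{Ca}. Once shocks are present, the kinetic solution resolves each jump by a thin layer. Profiles for weak shocks were constructed in \cite{CN,LY,MZ}. Yu \cite{Yu} justified the limit for piecewise smooth flows, and Huang, Wang, Wang and Yang \cite{HWWY} did so for generic Riemann solutions, away from the layers. Recently Choe, Kang and Kim \cite{CKK} proved convergence to generic Riemann solutions in $L^2$ of the whole space-time. They used the method of $a$-contraction with shifts, which Wang and Yu \cite{WY} had applied to the long-time behavior of \eqref{BE}.

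All these results are perturbative on the scale of the mean free path. In \cite{CKK}, the squared $L^2$ distance between the initial data and the Riemann data is a small multiple of $\kappa$, and scaled derivatives up to second order obey the same bound. This excludes a disturbance of size one on a few mean free paths. It also excludes every disturbance that tends to zero more slowly than $\sqrt\kappa$. Such results therefore do not tell whether the Riemann solution is stable among hydrodynamic limits, or even whether it is the only limit with its initial data. The Euler system alone does not settle the matter. The relative entropy method gives the stability of a shock among bounded weak solutions with strong traces \cite{LV}, and hydrodynamic limits are not known to have such traces.

For the barotropic Navier--Stokes system the question was answered by Kang and Vasseur \cite{KV1,KV2}, who proved a contraction estimate for viscous shocks under arbitrarily large perturbations. Their theory has been extended to small $BV$ solutions \cite{CKV} and to the Brenner--Navier--Stokes--Fourier system \cite{EEK}. Entropy waves of the Navier--Stokes--Fourier system are treated in \cite{FLV}. To our knowledge no such estimate was known for Boltzmann shocks. We prove one here.

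\begin{theorem}[Informal statement of Theorems \ref{T1} and \ref{T2}]
Consider the solutions of \eqref{BE} whose density, velocity and temperature stay in a fixed compact set. Among them, every sufficiently weak shock profile is stable up to a shift: for any perturbation and any $\kappa$, the relative entropy never exceeds twice its initial value. Suppose moreover that the initial data converge in relative entropy, at any rate, to Riemann data whose solution has only such weak shocks. Then the solutions converge to the Riemann solution.
\end{theorem}

The bounds on $(\rho,u,\theta)$ in this statement are a hypothesis. They concern only macroscopic quantities, as in the $L^\infty$ theory of conservation laws and in the conditional regularity theory of \cite{IS}. We do not know how to prove them uniformly in $\kappa$ for perturbations of macroscopic size, and we do not treat strong shocks. We do prove the bounds for perturbations of any fixed size on the kinetic scale.

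\begin{theorem}[Informal statement of Theorem \ref{T3}]
Let $K$ be arbitrary and let the shock be weak in terms of $K$. Bounded initial data away from vacuum, with relative entropy at most $K\kappa$, give rise to a global solution. It satisfies the estimate above and converges to the shifted profile as $t\to\infty$.
\end{theorem}

\subsection{Main difficulties and strategy}

We use a weighted and shifted relative entropy, as in \cite{KV1}, but we take the full kinetic entropy relative to the exact profile $F$. Three difficulties arise.

First, $F$ is not a Maxwellian, and the usual macro--micro decomposition leaves errors that can only be absorbed when the perturbation is small and smooth. We compare $f$ instead with $Fe^{w}$, where $w$ is the collision invariant for which $f$ and $Fe^w$ have the same moments. The entropy dissipation relative to $F$ does not change when $F$ is replaced by $Fe^w$. It therefore controls $f-Fe^w$ with no error term, however large $w$ is.

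Second, the contraction argument needs a bound on the gradient of $w$, and no derivative of $f$ is available. We take the logarithm of $f/F$. This turns the equation into a \emph{linear} transport equation for $w$, with remainders controlled by the dissipation. Because $w$ is a collision invariant, that equation is elliptic in $(t,x)$. It yields an inequality of Korn type, valid at all amplitudes. Korn inequalities play a related role in \cite{DV}.

Third, the gradient bound must have the sharp Chapman--Enskog constant in the layer. We obtain this constant by duality. A compactness argument then reduces the contraction estimate to the nonlinear Poincar\'e inequality of \cite{KV1}.

Large velocities are handled by showing that the macroscopic bounds imply a Maxwellian upper bound, uniformly in time. For the homogeneous equation such bounds are due to Gamba, Panferov and Villani \cite{GPV}. The unconditional result also uses an interaction functional in the tradition of Bony and Cercignani \cite{Bo,Ce}. That tradition led to large-data strong solutions for truncated kernels \cite{BCP,Wy}, and Zhu \cite{Zh} has just proved pointwise bounds on finite time intervals for hard spheres in one space dimension. We need bounds that are uniform in time, between different end states, and we prove them directly.

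Section 2 states the results and Section 3 collects preliminaries. Section 4 introduces the weight and the shift and states the main proposition. Section 5 deduces Theorems \ref{T1} and \ref{T2} from it. Sections 6 and 7 prove the proposition, and Section 8 proves Theorem \ref{T3}. The Maxwellian bound and the properties of the profile are proved in the Appendix.

\section{Statement of the main results}

\subsection{Solutions and relative entropy}

We write $Q(f,g)=Q^+(f,g)-f\,\nu[g]$, where
\[
Q^+(f,g)=\iint|\xi-\xi_*|\,f'g_*'\,d\xi_*d\Omega,\qquad \nu[g]=\int|\xi-\xi_*|\,g_*\,d\xi_*,\qquad
\xi',\xi_*'=\frac{\xi+\xi_*}2\pm\frac{|\xi-\xi_*|}2\,\Omega .
\]
Here $d\Omega$ is the uniform probability on $\mathbb S^2$. A \emph{solution} is a function $f\ge0$ that satisfies \eqref{BE} along almost every characteristic and, on each bounded time interval, is bounded by some Maxwellian. Data bounded by $Ae^{-\beta|\xi|^2}$ have a unique solution, bounded by $2Ae^{-\beta|\xi|^2/2}$, for a time that depends only on $A,\beta,\kappa$; see \cite{KS}. Pointwise statements are understood almost everywhere.

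For $A\ge1$ let
\[
\cK_A=\{A^{-1}\le\rho\le A,\ A^{-1}\le\theta\le A,\ |u|\le A\}.
\]
A solution on $[0,T]$, $T\le\infty$, belongs to $\cS_A$ if $f_0\le Ae^{-|\xi|^2/A}$ and its fields take values in $\cK_A$. The relative entropies are
\[
h(a|b)=a\ln\frac ab-a+b,\qquad \sH(f|g)=\int h(f|g)\,d\xi,\qquad \cH(f|g)=\int_\R\sH(f|g)\,dx .
\]
For a Lax shock $(U_-,U_+,\sigma)$ of small strength $\delta=|U_+-U_-|$, we denote by $F(x,\xi)$ its Boltzmann profile for $\kappa=1$, and we put $F^\kappa(x,\xi)=F(x/\kappa,\xi)$.

\subsection{Statement of the main theorems}

\begin{theorem}[Stability under large perturbations]\label{T1}
For every $A\ge1$ there are $\delta_0,c>0$ with the following property. Let $U_\pm\in\cK_A$ be joined by a Lax shock of strength $\delta\le\delta_0$. Let $\kappa>0$ and $f\in\cS_A$, with $\cH(f_0|F^\kappa)<\infty$. Then there is a Lipschitz function $X$ with $X(0)=0$ such that $F^\kappa_t:=F^\kappa(\cdot-\sigma t-X(t))$ satisfies
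\begin{equation}\label{main}
\cH(f(t)|F_t^\kappa)+c\,\delta^2\int_0^t|\dot X|^2ds\le2\,\cH(f_0|F^\kappa),\qquad 0\le t\le T .
\end{equation}
If $T=\infty$, then also $\sup_{x_0}\int_{x_0}^{x_0+\kappa}\sH(f(t)|F_t^\kappa)\,dx\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Hydrodynamic limit]\label{T2}
Let $U^E$ be a Riemann solution of the Euler system with values in $\cK_A$, whose shocks have strength at most $\delta_0(A)$. Its rarefaction waves and its contact discontinuity, including the jump in tangential velocity, may have any strength. Let $f^\kappa\in\cS_A$ solve \eqref{BE} on $[0,T]$, $T<\infty$, and put
\[
E_0=\limsup_{\kappa\to0}\cH(f_0^\kappa|M[U^E(0)]).
\]
Then, with $C$ depending only on $A$, $U^E$ and $T$,
\[
\limsup_{\kappa\to0}\ \sup_{t\le T}\ \cH(f^\kappa(t)|M[U^E(t)])\le C\big(E_0+\sqrt{E_0}\big).
\]
In particular, if $E_0=0$, then $f^\kappa\to M[U^E]$ in $L^\infty(0,T;L^2_{x,\xi})$.
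\end{theorem}

\begin{theorem}[No a priori hypothesis]\label{T3}
For every $K\ge1$ there are $A\ge K$ and $\delta_1>0$ with the following property. Let $U_\pm\in\cK_K$ be joined by a Lax shock of strength at most $\delta_1$, let $\kappa>0$, and suppose that
\[
K^{-1}\mathbf 1_{|\xi|\le1/K}\le f_0\le Ke^{-|\xi|^2/K},\qquad \cH(f_0|F^\kappa)\le K\kappa .
\]
Then the solution is global, belongs to $\cS_A$, and satisfies the conclusions of Theorem \ref{T1}.
\end{theorem}

\section{Preliminaries on the Boltzmann equation and the shock profile}

From now on $c$ and $C$ denote positive constants that depend only on $A$, unless we say otherwise. We write
\[
\cT=\partial_t+\xi_1\partial_x,\qquad d\pi=|\xi-\xi_*|\,d\xi\,d\xi_*\,d\Omega,\qquad \se=|\xi|^2+|\xi_*|^2 .
\]
The measure $d\pi$ is invariant under the exchange of the two particles, and under the exchange of primed and unprimed velocities. We often use
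\begin{equation}\label{hineq}
h(a|b)\ge(\sqrt a-\sqrt b)^2,\qquad \frac{(a-b)^2}{2\max(a,b)}\le h(a|b)\le\frac{(a-b)^2}b .
\end{equation}

\subsection{The gain term and Maxwellian bounds}

\begin{lemma}\label{gain}
With $\av\xi=(1+|\xi|^2)^{1/2}$,
\begin{gather}
\|Q^+(f,g)\|_\infty\le C(\|f\|_\infty\|g\|_\infty)^{1/3}(\|f\|_1\|g\|_1)^{2/3},\label{gain1}\\
\|Q^+(f,g)\|_\infty\le C\|\av\xi f\|_2\|\av\xi g\|_2,\qquad \|\nabla_\xi Q^+(f,g)\|_2\le C\|\av\xi^2f\|_2\|\av\xi^2g\|_2 .\label{gain2}
\end{gather}
\end{lemma}

\begin{proof}
The last bound is the smoothing property of \cite{Li,BD}. For the others, put $L_f(e)=\int_0^\infty sf(\xi+se)\,ds$. Carleman's representation reads
\[
Q^+(f,g)(\xi)=c\int_{\mathbb S^2}L_f(e)\int_{\mathbb S^2\cap e^\perp}L_g\;de .
\]
Integration over great circles maps $L^{3/2}(\mathbb S^2)$ into $L^3(\mathbb S^2)$ \cite{OS,Ch}. Hence $|Q^+(f,g)|\le C\|L_f\|_{3/2}\|L_g\|_{3/2}$. Splitting the integral in $s$ gives $|L_f|^{3/2}\le C\|f\|_\infty^{1/2}\int s^2|f|\,ds$. The Cauchy--Schwarz inequality gives $L_f^2\le C\int s^2\av{\xi+se}^2f^2ds$. It remains to integrate in $e$.
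\end{proof}

The next result is proved in the Appendix.

\begin{proposition}\label{gauss}
There are $C,\beta>0$, independent of $T$ and $\kappa$, such that every $f\in\cS_A$ satisfies $f\le Ce^{-\beta|\xi|^2}$.
\end{proposition}

We decrease $\beta$ so that $M[U]\le Ce^{-2\beta|\xi|^2}$ for $U$ in a neighborhood of $\cK_A$. For functions between $0$ and $Ce^{-\beta|\xi|^2}$, \eqref{hineq} gives
\begin{equation}\label{star}
\|g_1-g_2\|_*^2:=\int e^{\beta|\xi|^2}(g_1-g_2)^2d\xi\le C\,\sH(g_1|g_2).
\end{equation}

\subsection{Boltzmann shock profile}

We use Galilean transformations, reflection and scaling to take $\kappa=1$ and $\sigma=0$, with the gas flowing to the right. Then $\xi_1F_x=Q(F,F)$. Let $M_F$ be the Maxwellian with the same moments as $F$. Its Mach number passes through $1$, so we may also arrange that
\[
M_F(0)=M_0:=M[1,u_0,1],\qquad u_0=(c_0,0,0),\qquad c_0=\sqrt{5/3}.
\]
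These changes divide $\cH$ by $\kappa$ and replace $A$ by a constant depending on $A$.

For a function $g(\xi)$, write $\av g=\int gM_0\,d\xi$. Let $\cN$ be the space of collision invariants, with norm $|w|^2=\av{w^2}$. The quadratic form $\av{\xi_1w^2}$ on $\cN$ has eigenvalues $0$, $c_0$ (three times) and $2c_0$. With $\bar\xi=\xi-u_0$, its null direction is
\[
\varphi=\sqrt{3/10}\,\big(c_0\bar\xi_1-|\bar\xi|^2/3\big),\qquad \Gamma:=\av{\xi_1\varphi^3}=(3/10)^{3/2}\,\frac{40c_0}9>0 .
\]
We write $w=w_1\varphi+w_\perp$ with $w_1=\av{w\varphi}$. Let $\mathsf Lg=-M_0^{-1}\big(Q(M_0,M_0g)+Q(M_0g,M_0)\big)$ be the linearized operator. Since $\xi_1\varphi\perp\cN$, we can define
\[
\hat\varphi=\mathsf L^{-1}(\xi_1\varphi),\qquad \nu_0=\av{\hat\varphi\,\xi_1\varphi}=\av{\hat\varphi\,\mathsf L\hat\varphi}>0,\qquad k_0=\frac\Gamma{2\nu_0},\qquad \omega(y)=\frac{k_0}{2\cosh^2(k_0y)} .
\]
Note that $\int\omega=1$. From now on we measure the strength by $\delta=\av{\varphi\ln(M[U_-]/M_0)}$. The proof of the next lemma, in the Appendix, shows that this is comparable to $|U_+-U_-|$. Put
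\[
\eps(x)=\delta^2e^{-c\delta|x|},\qquad \|g\|_\tau=\|e^{-\tau|\xi|^2}g/M_0\|_{L^2_\xi}.
\]

\begin{lemma}\label{profile}
For each small $\tau>0$ and all sufficiently small $\delta$, with constants depending on $\tau$,
\begin{gather}
F/M_0\ge ce^{-\tau|\xi|^2},\qquad |F/M_0-1|\le C\delta e^{\tau|\xi|^2},\label{P1}\\
\|F-M_F\|_\tau+\|F_x\|_\tau\le C\eps,\qquad \|F_x+2\delta^2\omega(\delta x)\varphi M_0\|_\tau\le C\sqrt\delta\,\eps .\label{P2}
\end{gather}
Moreover, $\|F-M[U_\pm]\|_\tau\le C\delta e^{-c\delta|x|}$ for $\pm x\ge0$.
\end{lemma}

We fix $\tau$ to be a small multiple of $\beta$, and we put $\varpi=FF_*/(F'F_*')$. This ratio would be $1$ if $F$ were a Maxwellian. Comparing $F$ with $M_0$ and with $M_F$, we obtain
\begin{equation}\label{ratio}
|\varpi^{\pm1}-1|\le C\delta e^{\beta\se/100},\qquad \int(\varpi^{\pm1}-1)^2e^{-\beta\se/2}d\pi\le C\eps^2 .
\end{equation}

\section{Main proposition: a priori estimates}

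\subsection{Relative entropy identity}

Let $f\in\cS_A$ and let $X$ be Lipschitz. The functions $F$, $\varpi$ and $\eps$ are now evaluated at $x-X(t)$. Put $G=f/F$, $\sH=\sH(f|F)$ and $q=\int\xi_1h(f|F)\,d\xi$. Then
\begin{equation}\label{local}
\partial_t\sH+\partial_xq=-D+B+\dot X\int(G-1)F_x\,d\xi,
\end{equation}
where
\[
D=\frac12\int h(ff_*|\varpi f'f_*')\,d\pi,\qquad B=\frac12\int(\varpi^{-1}-1)(f-F)(f-F)_*\,d\pi .
\]
Indeed, $\cT h(f|F)=Q(f,f)\ln G-(G-1)\big(Q(F,F)-\dot XF_x\big)$. With $\sa=GG_*$ and $\sfb=G'G_*'$, symmetrization gives
\[
\int\big[Q(f,f)\ln G-(G-1)Q(F,F)\big]d\xi=\frac12\int FF_*\Big[\sa\ln\frac\sfb\sa-G'-G_*'+G+G_*\Big]d\pi .
\]
The last bracket equals $-h(\sa|\sfb)+(G'-1)(G_*'-1)-(G-1)(G_*-1)$, and \eqref{local} follows. Zeros of $f$ cause no difficulty. Along characteristics $fe^{\int\nu}$ is nondecreasing, so $h(f|F)$ is absolutely continuous. The only term that is not obviously integrable, $Q^+\ln G$ on $\{G<1\}$, has a sign.

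\subsection{Perturbation variables}

By \eqref{P1} and the inverse function theorem, there is a unique $w=w(t,x)\in\cN$ such that
\[
P:=Fe^w
\]
has the same mass, momentum and energy as $f$. The Maxwellian $M_0e^w$ has fields within $O(\delta)$ of those of $f$. Hence $|w|\le C$ and $ce^{-C|\xi|^2}\le P\le Ce^{-\beta|\xi|^2}$. We have
\begin{equation}\label{pyth}
h(f|F)=h(f|P)+h(P|F)+w(f-P),\qquad \sH=\sH(f|P)+\sH(P|F),\qquad c|w|^2\le\sH(P|F)\le C|w|^2 .
\end{equation}
The key point is that $PP_*/(P'P_*')=\varpi$. Thus $D$ is also the dissipation relative to $P$, and it vanishes when $f=P$. The following lemma is proved in Section 6.

\begin{lemma}\label{coer}
For small $\delta$ we have $\int\av\xi\,h(f|P)\,d\xi\le CD$. The same holds with $F$ replaced by $M_0$. In that case $P$ is the local Maxwellian of $f$, and $D$ is the usual entropy dissipation $D_0=-\int Q(f,f)\ln f\,d\xi$.
\end{lemma}

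Together with \eqref{star} and \eqref{ratio}, this gives
\begin{equation}\label{crude0}
\|f-P\|_*^2\le CD,\qquad |q|\le C\min(1,\sH+D),\qquad |B|\le C\eps\sH,\qquad \sH\le C\min(1,|w|^2+D).
\end{equation}

\subsection{Dynamical shift and weight function}

Let $\lambda=\sqrt\delta$ and $y=\delta(x-X(t))$. Define
\[
a=1-\lambda\int_{-\infty}^y\omega,\qquad E=\int a\sH\,dx,\qquad Z=\int\omega|w|^2dy,
\]
\[
Y=\int\Big[-a_x\sH+a\int(G-1)F_x\,d\xi\Big]dx,\qquad \cB=\int(a_xq+aB)\,dx .
\]
The integrals $Y$, $Z$ and $\cB$ converge for every $f\in\cS_A$, whatever its behavior at infinity. The shift is a solution of
\begin{equation}\label{shift}
\dot X=\max\big\{-C_*,\ \min\{-Y/\delta^2,\ c_0/4\}\big\},
\end{equation}
where $C_*\ge2A$ is fixed in Section 7. It exists by Carath\'eodory's theorem, since $Y$ is bounded and continuous in $X$. Put $\Phi=-\dot XY$. This is a Lipschitz function of $Y$, and
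\begin{equation}\label{Phi}
\Phi\ge\delta^2\dot X^2,\qquad \Phi\ge\min(Y^2/\delta^2,\ c|Y|).
\end{equation}
When $E$ is finite, \eqref{local} gives
\begin{equation}\label{Eid}
\dot E=\cB-\Phi-\int aD\,dx .
\end{equation}
By \eqref{crude0},
\begin{equation}\label{crude}
|\cB|+\delta Z\le C\min\Big(1,\ \delta^{3/2}\int(\sH+D)\,dx\Big).
\end{equation}

The asymmetry in \eqref{shift} ensures that the gas always crosses the layer in the same direction.

\begin{lemma}\label{massflux}
Let $j_F=\int\xi_1F\,d\xi$, which is a constant, and let $j(t)=\int\omega\,\rho\,(u_1-\dot X)\,dy$. Then $j>0$ and $|j-j_F|\le C(\sqrt Z+|\dot X|)$.
\end{lemma}

\begin{proof}
The second claim holds because $f$ and $Fe^w$ have the same moments. If $Z$ is below a small constant, the averages of $\rho$ and $\rho u_1$ are close to $1$ and $c_0$, and $j>0$ because $\dot X\le c_0/4$. Otherwise $Y\ge c\lambda Z-C\delta\ge C_*\delta^2$ for small $\delta$. Then $\dot X=-C_*$, and $u_1-\dot X>0$.
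\end{proof}

\subsection{Main proposition}

\begin{proposition}\label{MP}
Let $f\in\cS_A$, let $\delta$ be small, and let $X$ solve \eqref{shift} with any initial value.
\begin{enumerate}
\item[(i)] If $E(0)<\infty$, then for $t\le T$,
\[
E(t)+c\int_0^t\Big(\Phi+\delta Z+\int D\,dx\Big)ds\le(1+C\sqrt\delta)\,E(0).
\]
If $T=\infty$, then also $\sup_{x_0}\int_{x_0}^{x_0+1}\sH\,dx\to0$ as $t\to\infty$.
\item[(ii)] In general, for $t\le T$ and $L\ge\delta^{-2}$,
\[
\int_0^t\big[\cB-\Phi+c(\Phi+\delta Z)\big]ds\le\int_0^t\int_{|x-X|\le2L}aD\,dx\,ds+C_\delta\Big(L+\frac tL\Big).
\]
\end{enumerate}
\end{proposition}

\section{Proof of the main results}

\subsection{Stability of a single shock}

Theorem \ref{T1} follows from Proposition \ref{MP}(i), from \eqref{Phi}, and from $1-\sqrt\delta\le a\le1$. On returning to the original variables, every term in \eqref{main} is multiplied by $\kappa$, apart from a bounded factor in the shift term. \qed

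\subsection{Convergence to the Riemann solution}

We prove Theorem \ref{T2} in the original variables. Constants may now depend on $U^E$ and $T$, and we assume $E_0<\infty$. We describe the treatment of a $1$-shock joining $U_-$ to $U_*$ with speed $\sigma_1$. A $3$-shock is treated at the same time and in the same way. If there is no shock, Step 2 needs no inner density. Fix a small $b>0$. The symbol $o(1)$ refers to $\kappa\to0$ with $b$ fixed, and the constants $c$, $C$ do not depend on $b$.

\smallskip\noindent\emph{Step 1: rarefaction waves and the contact discontinuity.}
Let $\sy(t,x)$ be the mass coordinate of $f^\kappa$, defined by $\sy_x=\rho$, $\sy_t=-\rho u_1$ and $\sy(0,0)=0$. Let $U^L(t,\sy)$ be the Riemann solution written in its own mass coordinate. We modify $U^L$ in three ways.
\begin{itemize}
\item Remove each shock, by continuing its inner state outward.
\item Replace the contact discontinuity by a stationary Lipschitz transition in $|\sy|\le b$, with $p$ and $u_1$ constant.
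\item Evaluate each rarefaction fan at time $t+Cb$, so that it lies in $|\sy|>b$.
\end{itemize}
The result $\bar U(t,\sy)$ is a Lipschitz solution of the Lagrangian Euler system, and $\partial_\sy\bar u_1\ge0$.

Let $\bar M=M[\bar U(t,\sy(t,x))]$. On functions of $(t,\sy)$, the operator $\cT$ acts as $\partial_t+\rho(\xi_1-u_1)\partial_\sy$. Hence
\begin{equation}\label{outer}
\partial_t\big[\bar\theta\,\sH(f|\bar M)\big]+\partial_x\int\xi_1\bar\theta\,h(f|\bar M)\,d\xi=-\frac{\bar\theta D_0}\kappa+\mathsf R(f),
\end{equation}
where
\[
\mathsf R(f)=\int\big(\partial_t+\rho(\xi_1-u_1)\partial_\sy\big)\big[\bar\theta\,h(f|\bar M)\big]d\xi
\]
and the derivatives fall only on $\bar U$. Let $v=1/\rho$ and let $s$ be the specific entropy. For a Maxwellian, a direct computation gives
\begin{align*}
v\,\mathsf R(M[U])&=-\bar\theta_t(s-\bar s)+\bar p_t(v-\bar v)-(\bar u_{1t}+\bar p_\sy)(u_1-\bar u_1)-(p-\bar p)\,\bar u_{1\sy}\\
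&=-\bar u_{1\sy}\big[p-\bar p-p_v(\bar v,\bar s)(v-\bar v)-p_s(\bar v,\bar s)(s-\bar s)\big]\le0 .
\end{align*}
Here we used $\bar v_t=\bar u_{1\sy}$, $\bar s_t=0$, $\theta_v=-p_s$, and the convexity of $p=c\,e^{2s/3}v^{-5/3}$. This sign is the one used in \cite{CFL}.

By Lemma \ref{coer}, $|\mathsf R(f)-\mathsf R(M[U])|\le C|\nabla\bar U|\sqrt{D_0}$ when $U$ is the field of $f$. The identity \eqref{outer} with a constant reference state and a cutoff shows that $\iint D_0=O(\kappa)$ on compact sets. Since $\nabla\bar U$ has compact support, the positive part of the right side of \eqref{outer} is $o(1)$ in $L^1$.

\smallskip\noindent\emph{Step 2: insertion of the shock layer.}
Let $X_1(t)$ be the position of the layer given by \eqref{shift}, started at the point where $\sy=-2b$. The $\omega$-average of $\sy$ over the layer differs from $\sy(t,X_1(t))$ by $O(\kappa)$, and its time derivative is $-j$. By Lemma \ref{massflux}, $\sy(t,X_1(t))\le-2b+O(\kappa)$ for all $t$. So with $d=b/(4A)$, we have $\bar U=U_*$ on $|x-X_1|\le2d$ for small $\kappa$.

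Let $\alpha=\theta_*/(1-\lambda)$, and write $a$ and $F$ in the original variables. Define
\[
e^{\rm in}=\alpha\,a\,\sH(f|F),\qquad
e^{\rm out}=\begin{cases}\alpha\,\sH(f|M[U_-]),&x<X_1,\\ \bar\theta\,\sH(f|\bar M),&x>X_1,\end{cases}\qquad
\mathcal E=\int\big[\zeta e^{\rm in}+(1-\zeta)e^{\rm out}\big]dx .
\]
Here $\zeta=\zeta(x-X_1)$ is a smooth cutoff equal to $1$ on $[-d,d]$ and supported in $[-2d,2d]$. Where $\zeta'\ne0$, the two densities and their fluxes differ by $o(1)$, by Lemma \ref{profile}. The terms containing $\zeta'$ in $d\mathcal E/dt$ therefore cancel up to $o(1)$. Finiteness of $\mathcal E$ follows from a cutoff at infinity, as in Section 7.2.

We use \eqref{outer} for the outer density. For the inner density we use \eqref{local} and Proposition \ref{MP}(ii) with $L=\kappa^{-1/2}$. The dissipation required there lies within distance $O(\sqrt\kappa)$ of $X_1$, where $\zeta=1$. After rescaling, the error $C_\delta(L+t/L)$ is $O(\sqrt\kappa)$. We obtain
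\begin{equation}\label{macro}
\mathcal E(t)+c\int_0^t\big(|\dot X_1-\sigma_1|^2+Z\big)ds\le\mathcal E(0)+o(1)\le C(E_0+b)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Put $\epsilon=E_0+b+\sqrt{E_0+b}$. By \eqref{macro} and Lemma \ref{massflux}, the mass coordinate of $X_1(t)$ is within $C\epsilon+o(1)$ of that of the exact shock. Also $\bar U$ differs from $U^L$ by $O(b)$ in $L^1$ on the inner side of the shocks. Fix $R$ so large that $|\sy|\le R$ contains all the waves. Then \eqref{macro} yields, uniformly in $t\le T$,
\[
\cH\big(f^\kappa|M[U^L(t,\sy)]\big)+\|U^\kappa-U^L\|_{L^1(|\sy|\le R)}\le C\epsilon+o(1).
\]
Let $\Delta(t,\sy)$ be the difference between the positions of the particle $\sy$ in the two flows. It satisfies $\Delta_\sy=v^\kappa-v^L$, $\Delta_t=u_1^\kappa-u_1^L$ and $\Delta(0,0)=0$. Hence $|\Delta|\le C\epsilon+o(1)$ for $|\sy|\le R$. Since $U^L(t,\sy(t,x))=U^E(t,x-\Delta)$ and $U^E$ has bounded variation, replacing $U^L$ by $U^E$ costs at most $C\epsilon+o(1)$. Let $\kappa\to0$ and then $b\to0$. The convergence in $L^2$ follows from \eqref{star}. \qed

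\section{Microscopic and macroscopic estimates}

\subsection{Estimate of the microscopic dissipation}

\begin{proof}[Proof of Lemma \ref{coer}]
In this proof let $G=f/P$, $\sa=GG_*$, $\sfb=G'G_*'$ and $\mathsf h=h(f|P)$. Then $D=\frac12\int PP_*\,h(\sa|\sfb)\,d\pi$.

\smallskip\noindent\emph{Step 1: large velocities.}
By the bounds on $f$, there is a set $\mathcal O$ of measure at least $c$, inside a fixed ball, on which $c\le G\le C$. Let $|\xi|>R$ and $\xi_*\in\mathcal O$. For large $R$, at least half of the directions $\Omega$ give $|\xi'|,|\xi_*'|\ge|\xi|/4$. We consider only such collisions.

Distinguishing bounded and large values of $G$ gives $h(G|1)\le Ch(\sa|1)+Ch(G_*|1)$. We claim that
\[
h(\sa|1)\le Ch(\sa|\sfb)+Ce^{\beta|\xi|^2/100}(\sqrt\sfb-1)^2 .
\]
If $\sa\le9$, this follows from \eqref{hineq}. If $\sa>9$, we use $\ln\sa\le C|\xi|^2$. When $\sfb\le4$ or $\sa/\sfb\ge e^{\beta|\xi|^2/200}$, we have $h(\sa|\sfb)\ge c\,\sa\ln\sa$. In the remaining case, $\sa\ln\sa\le Ce^{\beta|\xi|^2/100}\sfb$ and $\sfb\le4(\sqrt\sfb-1)^2$. This proves the claim.

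Next, $P\le CPP_*\le Ce^{\beta|\xi|^2/100}P'P_*'$ by \eqref{ratio}, and
\[
P'P_*'(\sqrt\sfb-1)^2\le2f_*'\,\mathsf h'+2P'\,\mathsf h_*'\le Ce^{-\beta|\xi|^2/16}(\mathsf h'+\mathsf h_*').
\]
Therefore
\[
\mathsf h\le CPP_*\,h(\sa|\sfb)+Ce^{-c|\xi|^2}(\mathsf h_*+\mathsf h'+\mathsf h_*').
\]
Integrating against $d\pi$ gives $\int_{|\xi|>R}|\xi|\,\mathsf h\le CD+Ce^{-cR^2}\int\mathsf h$. For a fixed large $R$, we conclude that
\begin{equation}\label{tail}
\int\av\xi\,\mathsf h\,d\xi\le CD+C\int_{|\xi|\le R}\mathsf h\,d\xi .
\end{equation}

\smallskip\noindent\emph{Step 2: bounded velocities.}
Suppose the lemma fails. Then there is a sequence with $\delta_n\to0$ and $D_n/N_n^2\to0$, where $N_n^2=\int\av\xi\,\mathsf h_n$. Along a subsequence, $N_n\to N\ge0$ and $P_n$ converges locally uniformly to a Maxwellian $M$. The functions $g_n=(f_n-P_n)/N_n$ are bounded for $\|\cdot\|_*$ and have vanishing moments. By \eqref{hineq},
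\begin{equation}\label{Dl2}
\int e^{\beta\se/2}(\varpi f'f_*'-ff_*)^2d\pi\le CD .
\end{equation}
We use $\varpi P'P_*'=PP_*$, divide by $N_n$, and replace $\varpi$ by $1$ with the help of \eqref{ratio}. This gives
\begin{equation}\label{lin}
g_n'f_{n*}'+P_n'g_{n*}'-g_nf_{n*}-P_ng_{n*}\to0\quad\text{in }L^2(e^{\beta\se/2}d\pi).
\end{equation}
Integrating in $(\xi_*,\Omega)$, we find that in $L^2_{\rm loc}$,
\[
\nu[f_n]\,g_n=Q^+(g_n,f_n+P_n)-P_n\,\nu[g_n]+o(1).
\]
The right side is precompact by \eqref{gain2}. The functions $\nu[f_n]$ are equicontinuous and bounded below. So $g_n\to g$ in $L^2_{\rm loc}$ along a subsequence, and $g$ has vanishing moments.

We pass to the limit in \eqref{lin}. If $N>0$, then $f=M+Ng$ satisfies $f'f_*'=ff_*$, so it is a Maxwellian with the moments of $M$. If $N=0$, then $g/M$ is a collision invariant. In both cases $g=0$. By \eqref{hineq}, $\int_{|\xi|\le R}\mathsf h_n=o(N_n^2)$, which contradicts \eqref{tail}.
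\end{proof}

\subsection{Estimate of the gradient}

Fix a finite $T'\le T$, a length $L\in[\delta^{-2},\infty]$ and a time $L_0\ge1/\delta$. Let
\[
\chi(t,x)=\chi_0(t)\,\chi_1(|x-X(t)|/L).
\]
Here $0\le\chi_0,\chi_1\le1$. The function $\chi_1$ is Lipschitz, equals $1$ on $[0,1]$ and vanishes beyond $2$. The function $\chi_0$ vanishes outside $(0,T')$, equals $1$ on $[L_0,T'-L_0]$, and satisfies $|\chi_0'|\le1/L_0$. When $L=\infty$ we assume that $E$ is bounded on $[0,T']$.

Let $\ell\ge1$. A bar denotes convolution in $(t,x)$ with $\ell^{-2}\mathsf k(\cdot/\ell)$, where $\mathsf k$ is the square of a smooth function supported in $[-1,1]^2$ and $\int\mathsf k=1$. We abbreviate $\bar w=\overline{\chi w}$, and we put
\[
\Theta(t)=\int\big(|\nabla_{t,x}\bar w|^2+|\chi w-\bar w|^2+\chi^2D\big)dx,\qquad
D^\sharp=\chi^2\big[D+\delta^{-1/2}\eps^2(\sH+\dot X^2)\big],
\]
\[
\mathcal J=\iint\chi^2D,\qquad \mathcal L=\iint\chi^2\eps^2(\sH+\dot X^2),\qquad \mathcal R=\iint|\nabla_{t,x}\chi|^2\,\sH .
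\]
Finally, let $\tilde\varphi$ be a bounded function supported in a ball $\mathbb B$, with $\tilde\varphi\perp\cN$. Put $\Lambda(w)=\av{\tilde\varphi\,\xi_1w}$.

\begin{lemma}\label{korn}
With constants depending on $\tilde\varphi$, the following hold.
\begin{enumerate}
\item[(a)] $\int\Theta\,dt\le C_\ell(\mathcal J+\mathcal L+\mathcal R)$.
\item[(b)] Let $\gamma'>0$ and let $\delta$ be small. If $\chi=1$ on the square $(t,x)+[-\ell,\ell]^2$, then at $(t,x)$,
\[
|\partial_x\Lambda(\bar w)|\le\Big[\big(\av{\tilde\varphi\,\mathsf L\tilde\varphi}+\gamma'+C_{\gamma'}\overline{\sH}\big)^{1/2}+\frac C\ell+C\delta^{1/4}\Big]\big(\overline{D^\sharp}\big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We return to the notation $G=f/F$, $\sa=GG_*$, $\sfb=G'G_*'$. Choose $G_0\in(0,1)$ with $e^w\ge G_0$ on $\mathbb B$. Let $\operatorname{Log}$ be the $C^1$ function that equals $\ln$ on $[G_0,\infty)$ and is affine on $[0,G_0]$. On $\mathbb B$ we write $\operatorname{Log}G=w+r$. Then $|r|\le C|f-P|$, so $\|r\|_{L^2(\mathbb B)}^2\le CD$. The equations for $f$ and $F$ give
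\begin{equation}\label{logeq}
\cT(w+r)=S_1+S_2,
\end{equation}
where
\begin{align*}
S_1&=\frac{\operatorname{Log}'G}F\iint|\xi-\xi_*|\,F'F_*'\,(\sfb-\sa)\,d\xi_*d\Omega,\\
S_2&=G\operatorname{Log}'G\,\Big[\iint|\xi-\xi_*|\,(\varpi^{-1}-1)(f-F)_*\,d\xi_*d\Omega+\dot X\,\frac{F_x}F\Big].
\end{align*}
Since $F'F_*'(\sfb-\sa)=\varpi^{-1}(\varpi f'f_*'-ff_*)$, it follows from \eqref{Dl2}, \eqref{ratio} and \eqref{P2} that
\[
\|S_1\|_{L^2(\mathbb B)}^2\le CD,\qquad \|S_2\|_{L^2(\mathbb B)}^2\le C\eps^2(\sH+\dot X^2).
\]

(a) We have $\cT(\chi w)=S-\cT(\chi r)$, where $S=\chi(S_1+S_2)+(\cT\chi)\operatorname{Log}G$. Note that $\|\operatorname{Log}G\|^2_{L^2(\mathbb B)}\le C\sH$. Let $\zeta=(\zeta_0,\zeta_1)$ be the Fourier variable dual to $(t,x)$. A product of two nonzero polynomials is nonzero. By compactness, therefore,
\[
|\zeta|\,|\mathsf w|\le C\|(\zeta_0+\xi_1\zeta_1)\,\mathsf w\|_{L^2(\mathbb B)}
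\]
for all $\zeta\in\R^2$ and all complex collision invariants $\mathsf w$. Hence
\[
|\zeta|\,|\widehat{\chi w}|\le C\|\widehat S\|_{L^2(\mathbb B)}+C|\zeta|\,\|\widehat{\chi r}\|_{L^2(\mathbb B)} .
\]
The multipliers that define $\nabla\bar w$ and $\chi w-\bar w$ are bounded by $C_\ell\min(|\zeta|,1)$. Plancherel's theorem gives (a).

(b) Multiply \eqref{logeq} by $\tilde\varphi M_0$ and integrate in $\xi$. The term with $\partial_tw$ drops out, and
\[
\partial_x\Lambda(w)=\av{\tilde\varphi S_1}+\av{\tilde\varphi S_2}-\partial_t\av{\tilde\varphi r}-\partial_x\av{\tilde\varphi\,\xi_1r}.
\]
After convolution, the last three terms are bounded by $C(\delta^{1/4}+\ell^{-1})(\overline{D^\sharp})^{1/2}$. For the first term, write
\[
\av{\tilde\varphi S_1}=\int\Psi\,(\sfb-\sa)\,d\pi,\qquad \Psi=\tilde\varphi M_0\,\frac{\operatorname{Log}'G}F\,F'F_*' .
\]
By the symmetries of $d\pi$, we may replace $\Psi$ by $\Psi^s=\frac14(\Psi+\Psi_*-\Psi'-\Psi_*')$, where the last three functions are the images of $\Psi$ under those symmetries. By \eqref{hineq}, $D\ge\frac14\int FF_*(\sfb-\sa)^2/\max(\sa,\sfb)\,d\pi$. So
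\[
\av{\tilde\varphi S_1}^2\le\Xi\,D,\qquad \Xi=4\int\frac{(\Psi^s)^2\max(\sa,\sfb)}{FF_*}\,d\pi .
\]
The integrand of $\Xi$ is bounded by $Ce^{-\beta\se/2}$. As $\sH+\delta\to0$, dominated convergence gives
\[
\Xi\to\frac14\int M_0M_{0*}(\tilde\varphi+\tilde\varphi_*-\tilde\varphi'-\tilde\varphi_*')^2d\pi=\av{\tilde\varphi\,\mathsf L\tilde\varphi}.
\]
Hence $\Xi\le\av{\tilde\varphi\,\mathsf L\tilde\varphi}+\gamma'+C_{\gamma'}\sH$ for small $\delta$. Apply the Cauchy--Schwarz inequality to the convolution.
\end{proof}

We record what $\Theta$ controls in the variable $y$. With constants independent of $\ell$,
\begin{equation}\label{poinc}
\int|\chi w-\bar w|^2dy\le\delta\Theta,\qquad \int|\bar w_y|^2dy\le\frac\Theta\delta,\qquad |\bar w(y)|^2\le C(1+|y|)\Big(Z+\frac\Theta\delta\Big).
\end{equation}

\subsection{Expansion of the leading terms}

Let $J=[L_0+\ell,\,T'-L_0-\ell]$. For $t\in J$, put
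\[
\cD(t)=\Theta(t)+\int_{t-\ell}^{t+\ell}\Theta\,ds,\qquad \cD^\sharp(t)=\int\overline{D^\sharp}\,dx,\qquad N^2=Z+\cD/\delta .
\]
If $L<\infty$, we replace $f(t)$ by $Fe^{\chi w}$ in the region $|x-X|>L$ when computing $\cB$, $Y$, $\Phi$ and $Z$. This changes each of them by $O(e^{-c\delta L})$. It replaces $w$ by $\chi w$, and it replaces $D$ by a function bounded by $\chi^2D$. We keep the same letters for the modified quantities in the next lemma and in the proof of Lemma \ref{static}. The bounds \eqref{poinc} remain valid. Integrals containing $\omega$ are taken in $dy$.

\begin{lemma}\label{expand}
For $t\in J$,
\begin{align}
\cB&\le-c\lambda\int\omega|w_\perp|^2-\frac{\lambda\Gamma}3\int\omega w_1^3+\delta\Gamma\int\omega w_1^2+C\int\omega\big(\delta|w|^3+\lambda|w|^4\big)+C\big(\delta^{3/2}Z+\lambda\cD\big),\label{Bexp}\\
Y&=\lambda\int\omega\sH-2\delta\int\omega w_1+O\big(\delta Z+\delta^{3/2}N\big).\label{Yexp}
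\end{align}
Moreover, $\int\omega\sH\ge cZ$ and $\int\omega\sH=\frac12Z+O\big(\delta Z+\delta\cD+\int\omega|w|^3\big)$.
\end{lemma}

\begin{proof}
By \eqref{pyth}, Lemma \ref{coer} and \eqref{P1},
\begin{align*}
q&=\int\xi_1F(we^w-e^w+1)\,d\xi+O\big(D+|w|\sqrt D\big)\\
&=\tfrac12\av{\xi_1w^2}+\tfrac13\av{\xi_1w^3}+O\big(\delta|w|^2+|w|^4+D/\delta\big).
\end{align*}
We have $\av{\xi_1w^2}\ge c_0|w_\perp|^2$ and $\av{\xi_1w^3}=\Gamma w_1^3+O(|w_\perp||w|^2)$. Thus
\[
q\ge c|w_\perp|^2+\tfrac13\Gamma w_1^3-C\big(\delta|w|^2+|w|^4+D/\delta\big).
\]

When $f=P$, both $D$ and $\int Q(f,f)\ln G\,d\xi$ vanish. The computation leading to \eqref{local} then gives $B=-\int\xi_1F_x(e^w-1-w)\,d\xi$. In general, $B$ is a quadratic form in $f-F$ of norm at most $C\eps$ for $\|\cdot\|_*$. By \eqref{crude0} and \eqref{P2},
\[
B=\delta^2\omega\,\av{\xi_1\varphi w^2}+O\big(\delta^2\omega|w|^3+\sqrt\delta\,\eps|w|^2+\delta^{-1/2}\eps D\big),
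\]
and $\av{\xi_1\varphi w^2}=\Gamma w_1^2+O(|w||w_\perp|)$. Now integrate, using $a_x=-\lambda\delta\omega$, $a=1+O(\lambda)$ and $dx=dy/\delta$. By \eqref{poinc}, $\int e^{-c|y|}|w|^2dy\le CN^2$. The term $\delta\int\omega|w||w_\perp|$ is absorbed by Young's inequality. This proves \eqref{Bexp}.

In the same way,
\[
\int(G-1)F_x\,d\xi=-2\delta^2\omega w_1+O\big(\delta^2\omega|w|^2+\sqrt\delta\,\eps|w|+\eps\sqrt D\big),
\]
which gives \eqref{Yexp}. The last two claims follow from \eqref{pyth} and Lemma \ref{coer}.
\end{proof}

\section{Completion of the proof of the main proposition}

\subsection{The estimate at a fixed time}

We use two inequalities of Kang and Vasseur. The second is the case of \cite[Proposition 3.3]{KV1} in which the penalized term vanishes.

\begin{lemma}[\cite{KV1}]\label{KV}
Let $W\in L^2(0,1)$ with $I(W):=\int_0^1z(1-z)|W'|^2dz<\infty$. Then $\int(W-\int W)^2\le\frac12I(W)$. For every $C_1$ there is $\gamma\in(0,\frac14)$ such that, if $\int W^2\le C_1$ and $\int W^2+2\int W=0$, then
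\[
(1+\gamma)\int W^2+\frac23\int W^3\le(1-\gamma)\,I(W).
\]
\end{lemma}

Under the change of variable $z=\int_{-\infty}^y\omega$, we have $dz=\omega\,dy$ and $I(W)=(\nu_0/\Gamma)\int|W_y|^2dy$.

\begin{lemma}\label{static}
There are $C_*$, $\ell$ and $\gamma_1>0$ with the following property. For every $\gamma_2>0$, all sufficiently small $\delta$, and almost every $t\in J$,
\begin{equation}\label{stat}
\cB+\gamma_1\delta Z\le\tfrac12\Phi+(1-\gamma_1)\cD^\sharp+\gamma_2\cD+Ce^{-c\delta L}.
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{stat} without its last term for the modified quantities of Section 6.3. We assume that it fails, with $\gamma_1<1$, and reach a contradiction for small $\delta$.

\smallskip\noindent\emph{Step 1: the perturbation in the layer is small.}
By \eqref{Bexp}, $\cB+\delta Z\le C\lambda(Z+\cD)$. So $Z>0$ and $\cD\le C\lambda Z/\gamma_2$. Hence $\delta^{3/2}N\le\delta\sqrt Z$ for small $\delta$, and \eqref{Yexp} gives
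\[
Y\ge c\lambda Z-C\delta\sqrt Z ,
\]
with constants independent of $\gamma_2$, $\ell$ and $C_*$. There is thus a constant $C_1$ such that $Z\ge C_1\delta$ implies $Y\ge\frac c2\lambda Z\ge C_*\delta^2$. In that case $\Phi=C_*Y$. We fix $C_*$ so large that this implies \eqref{stat}. We may therefore assume
\[
Z\le C_1\delta,\qquad\text{so that}\qquad \lambda\sqrt Z\le\sqrt{C_1}\,\delta .
\]

Let $\gamma$ be given by Lemma \ref{KV} for this $C_1$. As $\tilde\varphi$ approaches $\hat\varphi$ in $L^2(\av\xi M_0)$, both $\Lambda(\varphi)$ and $\av{\tilde\varphi\,\mathsf L\tilde\varphi}$ tend to $\nu_0$. We fix $\tilde\varphi$, then $\gamma'$ and $\ell$, so that the following holds. Wherever $\overline\sH$ and $\delta$ are small enough, Lemma \ref{korn}(b) gives
\begin{equation}\label{sharp}
\overline{D^\sharp}\ge(1-\gamma/4)\,\nu_0\,\big|\partial_x\Lambda(\bar w)/\Lambda(\varphi)\big|^2 .
\end{equation}
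We put $\gamma_1=\gamma\min(\frac14,\frac\Gamma2)$.

\smallskip\noindent\emph{Step 2: all terms have size $\delta Z$.}
By \eqref{poinc}, $\int\omega|\bar w|^2\le CZ$, and $\sup_{|y|\le R}|\bar w|^2\le C_R\sqrt Z\,N$. We split the integral at $|y|=R$, and use the Cauchy--Schwarz inequality and \eqref{poinc} outside. Since $w-\bar w$ is bounded, this gives
\[
\int\omega|w|^3\le C_RZ^{5/4}N^{1/2}+Ce^{-cR}\sqrt Z\,N^2+C\delta\cD .
\]
Multiply by $\lambda$, take $R$ large, and apply Young's inequality. Then \eqref{Bexp} yields
\[
\cB+c\lambda\int\omega|w_\perp|^2\le C_{\gamma_2}\delta Z+\frac{\gamma_2}2\cD .
\]
Since \eqref{stat} fails, it follows that
\begin{equation}\label{sizes}
\cD+\cD^\sharp+\Phi+\lambda\int\omega|w_\perp|^2\le C_{\gamma_2}\,\delta Z .
\end{equation}

\smallskip\noindent\emph{Step 3: passage to the limit.}
Suppose that \eqref{stat} fails along a sequence $\delta\to0$. By \eqref{sizes} and \eqref{poinc}, the functions $-\bar w/\sqrt Z$ have derivatives bounded in $L^2(dy)$ and grow at most like $(1+|y|)^{1/2}$. Along a subsequence they converge locally uniformly. By \eqref{sizes} and $\delta/\lambda\to0$, the limit has the form $V(y)\varphi$. Moreover, $\int\omega V^2=1$. We may also assume that
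\[
\frac{\lambda\sqrt Z}{2\delta}\to\vartheta,\qquad \vartheta^2\le C_1 .
\]

By \eqref{Phi} and \eqref{sizes}, $Y=o(\delta\sqrt Z)$. Dividing \eqref{Yexp} by $\delta\sqrt Z$, we find
\begin{equation}\label{constraint}
\vartheta+2\int\omega V=0 .
\end{equation}
Dividing \eqref{Bexp} by $\delta Z$, we find
\[
\limsup\frac\cB{\delta Z}\le\Gamma\Big(1+\frac{2\vartheta}3\int\omega V^3\Big).
\]

On each bounded interval in $y$, we have $\chi=1$ on the squares used in Lemma \ref{korn}(b). Poincar\'e's inequality on those squares and \eqref{crude0} give $\overline\sH\le C(|\bar w|^2+\cD)\to0$. So \eqref{sharp} applies there. By weak lower semicontinuity,
\[
\liminf\frac{\cD^\sharp}{\delta Z}\ge(1-\gamma/4)\,\nu_0\int V_y^2\,dy .
\]
The failure of \eqref{stat} therefore implies
\begin{equation}\label{viol}
\Gamma\Big(1+\frac\gamma2+\frac{2\vartheta}3\int\omega V^3\Big)\ge(1-\gamma/4)^2\,\nu_0\int V_y^2\,dy .
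\end{equation}

If $\vartheta>0$, then $W=\vartheta V$ satisfies the hypotheses of Lemma \ref{KV}, by \eqref{constraint}. Hence
\[
\Gamma\Big(1+\gamma+\frac{2\vartheta}3\int\omega V^3\Big)\le(1-\gamma)\,\nu_0\int V_y^2\,dy .
\]
If $\vartheta=0$, then $\int\omega V=0$, so $\nu_0\int V_y^2\ge2\Gamma$ by the first part of Lemma \ref{KV}, and the same inequality holds. In both cases this contradicts \eqref{viol}.
\end{proof}

\subsection{Proof of Proposition \ref{MP}}

We return to the unmodified quantities. By \eqref{poinc}, \eqref{crude0} and \eqref{Phi},
\[
\mathcal L\le C\delta\int_0^{T'}(\delta Z+\Phi+\Theta)\,dt .
\]
Lemma \ref{korn}(a) then gives
\begin{equation}\label{Thetabd}
\int\Theta\,dt\le C(\mathcal J+\mathcal R)+C\delta\int_0^{T'}(\delta Z+\Phi)\,dt .
\end{equation}
Also $\int_J\cD\le C\int\Theta$ and $\int_J\cD^\sharp\le\mathcal J+\delta^{-1/2}\mathcal L$. We integrate \eqref{stat} over $J$, and choose $\gamma_2$ small and then $\delta$ small. This gives
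\begin{equation}\label{final}
\int_0^{T'}\Big(\cB-\frac34\Phi+\frac{\gamma_1}2\delta Z\Big)dt\le\Big(1-\frac{\gamma_1}2\Big)\mathcal J+C\mathcal R+\int_{[0,T']\setminus J}\big(|\cB|+\delta Z\big)dt+CT'e^{-c\delta L}.
\end{equation}

For (ii), take $L_0=L$. Then $\mathcal R\le C(1+T'/L)$, and the integral over the complement of $J$ is at most $CL$ by \eqref{crude}. Since $1-\gamma_1/2\le a$, the claim follows.

For (i), first multiply \eqref{local} by $a\,e^{-s\av x}$, use \eqref{crude0}, and let $s\to0$. This shows that $E$ is bounded on $[0,T']$, that $D$ is integrable there, and that \eqref{Eid} holds. Now take $L=\infty$ and $L_0=1/\delta$, and let $E^*=\sup_{[0,T']}E$. Then $\mathcal R\le C\delta E^*$. By \eqref{crude}, the integral over the complement of $J$ is at most $C\sqrt\delta\,E^*+C\delta^{3/2}\iint D$. Hence \eqref{Eid} and \eqref{final} give
\[
E(T')+c\int_0^{T'}\Big(\Phi+\delta Z+\int D\,dx\Big)dt\le E(0)+C\sqrt\delta\,E^* .
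\]
Since $T'$ is arbitrary, this proves the estimate in (i).

Finally, let $T=\infty$ and let $T'\to\infty$ in \eqref{Thetabd}. Then $\Theta$ is integrable in time. As $\bar w$ is bounded in $L^2_x$, we have $\sup_x|\bar w|^4\le C\Theta$. So the integral of $\sH+D$ over $[t-1,t]\times[x_0-1,x_0+2]$ tends to zero, uniformly in $x_0$. The identity \eqref{local}, multiplied by a cutoff, turns this into the last claim of (i). \qed

\section{Application: perturbations of any size on the kinetic scale}

We prove Theorem \ref{T3} in the normalized variables. In the next two lemmas, constants depend only on $K$, and \eqref{P1} is used with a fixed $\tau$. Let $\fm_V$ be the tail marginals and $k$ the exponent from Lemma \ref{marg} in the Appendix. Put
\[
\cM(t)=\sup_{x,\eta,V}\max(1,V)^k\,\fm_V(t,x,\eta),\qquad d=\int\Delta^2d\pi,\qquad \Delta=\sqrt{f'f_*'}-\sqrt{ff_*},
\]
and $d_I=\int_I\int d\,dx\,dt$ for a time interval $I$. Consider, for some shift $X$, the property
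\begin{equation}\label{hyp}
\cH(f(t)|F(\cdot-X(t)))\le2K\ \text{ on }[0,T],\qquad d_I\le13K\ \text{ whenever }I\subset[0,T],\ |I|\le1/\delta .
\end{equation}

\begin{lemma}\label{upper}
If \eqref{hyp} holds and $\delta$ is small, then $\cM\le C$ on $[0,T]$.
\end{lemma}

\begin{proof}
\emph{Step 1: collisions above a Maxwellian.}
Fix a Maxwellian $\mu\ge e^{2+|\xi|^2/8}F$ that is independent of $x$. Where $f>\mu$, we have $h(f|F)\ge f(1+|\xi|^2/8)$. Let
\[
g=(\sqrt f-\sqrt\mu)_+,\qquad \Sigma=\cT g^2=\frac g{\sqrt f}\,Q(f,f),
\]
\[
n=\int g^2g_*^2\,d\pi,\qquad n_1=\iint|\xi_1-\xi_{1*}|\,g^2g_*^2\,d\xi\,d\xi_* .
\]
Then $\int\av\xi^2g^2d\xi\le C\sH$. Since $f'f_*'-ff_*=\Delta^2+2\Delta\sqrt{ff_*}$ and $f\le2g^2+2\mu$,
\begin{equation}\label{Sig}
\int|\Sigma|\,d\xi\le d+C\sqrt d\,(n+\sH)^{1/2}.
\end{equation}
Where $gg_*>0$, the identity $\mu\mu_*=\mu'\mu_*'$ gives
\[
gg_*\le\sqrt{ff_*}-\sqrt{\mu\mu_*}\le|\Delta|+g'g_*'+g'\sqrt{\mu_*'}+g_*'\sqrt{\mu'} .
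\]
Square this, multiply by $|\Omega_1|$, and integrate against $d\pi$. Since $|\xi-\xi_*||\Omega_1|=|\xi_1'-\xi_{1*}'|$, we get $n\le8(d+n_1)+C\sH$.

To bound $n_1$, consider
\[
\mathcal I=\frac12\int\operatorname{sgn}(x-x_*)\operatorname{sgn}(\xi_1-\xi_{1*})\,g^2(x,\xi)\,g^2(x_*,\xi_*)\,dx\,d\xi\,dx_*\,d\xi_* .
\]
We have $|\mathcal I|\le C$ and $|\dot{\mathcal I}-\int n_1dx|\le C\|\Sigma(t)\|_{L^1}$. Let $S_I$ be the $L^1$ norm of $\Sigma$ over the time interval $I$. Then $\int_I\int(n+\sH)\le C(1+|I|+d_I+S_I)$, and \eqref{Sig} yields
\begin{equation}\label{SI}
S_I\le C\big(d_I+\sqrt{(1+|I|)\,d_I}\big).
\end{equation}

\smallskip\noindent\emph{Step 2: fluxes through a line.}
Fix a line $x=x_0+\eta t$. For $\phi\ge0$, let $j[\phi]=\int|\xi_1-\eta|\,\phi\,d\xi$ on this line. A characteristic with $\xi_1\ne\eta$ crosses the line at most once. So for $I=[t_0,t_1]$,
\begin{equation}\label{flux}
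\int_Ij[\phi]\,dt\le\|\phi(t_0)\|_{L^1}+\|\cT\phi\|_{L^1(I\times\R\times\R^3)} .
\end{equation}
For $\phi_+=(f-K_1\mu)_+$ with $K_1\ge4$, we have $|\cT\phi_+|\le2|\Sigma|$. Hence
\begin{equation}\label{fluxplus}
\int_Ij[\phi_+]\,dt\le\frac{2K}{\ln K_1}+2S_I .
\end{equation}

Next, let $\mu_0=c\,\mathbf 1_{|\xi|\le1}\le F/2$ and $\phi_-=(\mu_0-f)_+$. The set $\{\xi:f<\mu_0\}$ has measure at most $C\min(1,\sH)$, and $\nu[f]\le C(1+\sH)$ on it. As in \eqref{Sig}, we get $\int|\cT\phi_-|\,d\xi\le d+C\sqrt{d\,\sH}$. Since $f\ge\mu_0-\phi_-$, \eqref{flux} gives $\int_Ij[f]\ge c|I|-C$ whenever $d_I\le\min(1,1/|I|)$. We fix $T_0\ge1$ such that $cT_0-C\ge9$.

\smallskip\noindent\emph{Step 3: the marginals.}
It suffices to consider $V=0$ and $V\ge1$. Apply Lemma \ref{marg} with $W=\epsilon_0V$, on an interval $I=[t_0,t_1]$ with $|I|\le T_0$. Let $\cM^*=\sup_I\cM$. A function with $0\le\psi\le\psi^*$ on $\R$ satisfies $(\int\psi)^2\le8\psi^*\int|\eta'-\eta|\,\psi(\eta')\,d\eta'$. We apply this to the marginal of $\phi_+\mathbf 1_{|\xi|\ge W}$ and use $f\le K_1\mu+\phi_+$. This gives
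\[
\max(1,V)^k\,\mathsf S_{V,W}\le\max(1,V)^k\rho_W^2\le CK_1^2+C\cM^*j[\phi_+].
\]
By \eqref{fluxplus}, we can fix $K_1$ large and $s_0$ small such that $C\int_Ij[\phi_+]\le\frac18$ whenever $S_I\le s_0$. Integrating \eqref{margineq} along the line, we obtain for such $I$ and for $t\in I$,
\[
\max(1,V)^k\fm_V(t)\le e^{-\frac13\int_{t_0}^tj[f]}\cM(t_0)+\Big(\frac1{12}+\frac18\Big)\cM^*+C .
\]
Hence $\cM^*\le\frac43\cM(t_0)+C$. If in addition $|I|=T_0$ and $d_I\le1/T_0$, then $\cM(t_1)\le\frac12\cM(t_0)+C$.

Divide $[0,T]$ into consecutive windows of length $T_0$, the last one possibly shorter. By \eqref{SI}, there is $d_0>0$ such that the contraction just proved holds on every full window with $d_I\le d_0$. Any other window splits into boundedly many intervals with $S_I\le s_0$. So $\cM+1$ grows on it by at most a factor $C_2$. By \eqref{hyp}, among $m$ consecutive windows at most $m_0=13K/d_0$ have $d_I>d_0$, provided $mT_0\le1/\delta$. Fix $m$ with $C_2^{m_0}2^{m_0-m}\le\frac12$, and take $\delta\le1/(mT_0)$. Over each block of $m$ windows, $\cM$ is then at least halved, up to an additive constant. The lemma follows.
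\end{proof}

\begin{lemma}\label{lower}
Suppose that \eqref{hyp} holds and that $\cM\le\cM_1$ on $[0,T_1]$, where $T\le T_1\le T+1$. If $\delta$ is small in terms of $K$, then $f\in\cS_A$ on $[0,T_1]$, with $A$ depending only on $K$ and $\cM_1$.
\end{lemma}

\begin{proof}
The bound on $\cM$ controls $\rho$ and the energy density, and gives $\nu[f]\le C\av\xi$. It also bounds the marginal of $f$ in $\xi_1$, so a lower bound for $\rho$ implies one for $\theta$. It remains to bound $\rho$ from below.

Call a point good if $\sH\le h_0$ there. At a good point, $\min(f,M_0)$ is within $C(\sqrt{h_0}+\delta)$ of $M_0$ in $L^1_\xi$. For small $h_0$ and $\delta$, \eqref{gain1} then gives $Q^+(f,f)\ge c$ on $|\xi|\le2$. At each time $s\le T$, the points that are not good have measure at most $2K/h_0$. Let $t_*=\max(1,8K/h_0)$. If $t-s\ge t_*$, then $(s,x-(t-s)\xi_1)$ is good for at least half of the $\xi_1\in[\frac12,1]$. Duhamel's formula over $s\in[t-t_*-1,t-t_*]$ gives $\rho(t,x)\ge c$ for $t\ge t_*+1$. For earlier times, we use the lower bound on $f_0$.
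\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Property \eqref{hyp} holds for $T=0$. Suppose that it holds for some $T$. Lemmas \ref{upper} and \ref{lower} and Proposition \ref{gauss} bound $f$ on $[0,T]$ by a Maxwellian that depends only on $K$. The local theory continues $f$ to $[0,T+t_K]$, for some $t_K\le1$, with another such bound. By Lemma \ref{lower}, $f\in\cS_A$ on $[0,T+t_K]$, where $A$ depends only on $K$.

If $\delta$ is small in terms of this $A$, Proposition \ref{MP}(i) gives the first part of \eqref{hyp} on $[0,T+t_K]$. For $|I|\le1/\delta$, \eqref{Eid} and \eqref{crude} give $\int_I\int D\le3K$. By \eqref{hineq} and \eqref{ratio}, $d\le4D+C\eps^2$, so $d_I\le12K+C\delta^2\le13K$. Thus \eqref{hyp} holds on $[0,T+t_K]$. By induction, the solution is global and belongs to $\cS_A$.
\end{proof}

\begin{remark}
By Lemma \ref{profile}, the relative entropies of $f_0$ with respect to $F^\kappa$ and to the discontinuous shock differ by $O(\kappa)$. So Theorems \ref{T2} and \ref{T3} together give the hydrodynamic limit to a single weak shock with no a priori hypothesis. The data may be at squared distance $K\kappa$ from the shock, with $K$ arbitrary and the shock weak in terms of $K$, and no derivative of the data is required.
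\end{remark}

\appendix
\section{Appendix}

\subsection{An inequality for tail marginals}

Take $\kappa=1$. For $V\ge0$, define
\[
\fm_V(t,x,\eta)=\int_{\R^2}f(t,x,\eta,\zeta)\,\mathbf 1_{\eta^2+|\zeta|^2\ge V^2}\,d\zeta,\qquad \rho_V=\int\fm_V\,d\eta=\int_{|\xi|\ge V}f\,d\xi .
\]
Note that $\fm_V(\eta)=\fm_{\max(V,|\eta|)}(\eta)$. Hence, for $k\ge3$,
\begin{equation}\label{rhoV}
\fm_{V'}\le\mathsf A\,V'^{-k}\ \text{ for all }V'\ge V\quad\Longrightarrow\quad\rho_V\le3\mathsf A\,V^{1-k}.
\end{equation}

\begin{lemma}\label{marg}
There are absolute constants $k\ge5$ and $\epsilon_0\in(0,\frac14)$ such that, for $0\le W\le\epsilon_0V$,
\begin{equation}\label{margineq}
\big(\partial_t+\eta\partial_x+\nu_V+\tfrac13j[f]\big)\fm_V\le\tfrac1{12}\nu_V\,\mathsf A\,V^{-k}+\mathsf S_{V,W}.
\end{equation}
Here $\nu_V=\frac12V(\rho-\rho_W)$ and $j[f]=\int|\xi_1-\eta|f\,d\xi$, and
\[
\mathsf A=\sup\big\{V'^k\,\fm_{V'}(t,x,\eta'):V'^2\ge V^2-W^2,\ \eta'\in\R\big\},\qquad
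\mathsf S_{V,W}=\iint_{|\xi|,|\xi_*|\ge W,\ \se\ge V^2}ff_*\,d\xi\,d\xi_* .
\]
For $V=0$, the first term on the right of \eqref{margineq} is absent.
\end{lemma}

\begin{proof}
If $\xi_1=\eta$ and $|\xi|\ge V$, then $\nu[f]\ge(V-W)(\rho-\rho_W)\ge\frac32\nu_V$ and $\nu[f]\ge j[f]$. This gives the left side of \eqref{margineq}.

For fixed $\xi$ and $\xi_*$, the component $\xi_1'$ is uniformly distributed on an interval of length $|\xi-\xi_*|$. This cancels the collision kernel. So the gain term for $\fm_V(\eta)$ is at most the integral of $ff_*$ over the pairs that can produce $\xi_1'=\eta$ and $|\xi'|\ge V$. Pairs with both speeds at least $W$ contribute at most $\mathsf S_{V,W}$.

Consider such a pair with $|\xi_*|<W$. Then $|\xi|^2\ge V^2-W^2$. Let $\alpha\in(0,1)$ and $\epsilon_0\le\sqrt\alpha/8$. If $|\xi|<(1+\alpha)V$, then $|\xi_*'|^2\le(3\alpha+\epsilon_0^2)V^2$, and so
\[
|\xi_1-\eta|\le|\xi'-\xi|=|\xi_*'-\xi_*|\le2\sqrt\alpha\,V .
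\]
Suppose also that $(1-\epsilon_0^2)^{-k/2}\le2$. By \eqref{rhoV}, the admissible $\xi$ then carry mass at most $\mathsf AV^{1-k}\big(3(1+\alpha)^{1-k}+8\sqrt\alpha\big)$. Counting both orders of the pair, these collisions contribute at most
\[
\nu_V\,\mathsf AV^{-k}\big(12(1+\alpha)^{1-k}+32\sqrt\alpha\big).
\]
Choose $\alpha$ small, then $k$ large, then $\epsilon_0$ small.
\end{proof}

\subsection{Proof of Proposition \ref{gauss}}

We may assume that $\kappa=1$ and $T<\infty$. We repeatedly use the fact that $\psi'+\nu\psi\le\nu b$, with $\nu\ge0$, implies $\psi\le\max(\psi(0),b)$.

The bound on the energy density gives $\rho_W\le CW^{-2}$. So there is $W_0$ such that $\nu_V\ge V/(4A)$ whenever $W\ge W_0$. The total gain term for $\fm_V$ is at most $\rho^2$. Hence $\fm_V\le C$ for $V\ge V_0:=W_0/\epsilon_0$.

Let $V_1\ge2V_0$ be large, and let $\beta\le\min(V_1^{-2},1/(2A))$ be small. Write $V_R=\min(V,R)$, and define
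\[
\mathsf Z_R=\sup\big\{V^ke^{\beta V_R^2}\,\fm_V(t,x,\eta):V\ge V_0,\ t\le T,\ x,\eta\in\R\big\}.
\]
This is finite and continuous in $R\ge0$. The expression in the supremum is at most $\mathsf Z^*:=CV_1^k$ when $t=0$ or $V\le V_1$.

For $V>V_1$, apply Lemma \ref{marg} with $W=\min(\epsilon_0V,\beta^{-1/2})\ge\epsilon_0V_1$. Then $\mathsf A\le e\,\mathsf Z_Re^{-\beta V_R^2}$. In a pair counted by $\mathsf S_{V,W}$, let $\xi$ be the faster particle. Then $|\xi|^2\ge\max(V^2/2,V^2-|\xi_*|^2)$, so \eqref{rhoV} gives
\[
\mathsf S_{V,W}\le C\,\mathsf Z_RV^{1-k}e^{-\beta V_R^2}\int_{|\xi_*|\ge W}e^{\beta|\xi_*|_R^2}f_*\,d\xi_* .
\]
The last integral is at most
\[
e\rho_W+\mathbf 1_{R>\beta^{-1/2}}\int_{\beta^{-1/2}}^R2\beta s\,e^{\beta s^2}\rho_s\,ds\le CV_1^{-2}+C\,\mathsf Z_R\,\beta^{(k-1)/2}\,\mathbf 1_{R>\beta^{-1/2}} .
\]
Fix $V_1$ large and then $\beta$ small. If $R=0$ or $\mathsf Z_R\le2\mathsf Z^*$, the right side of \eqref{margineq} is then at most $\frac12\nu_V\mathsf Z_RV^{-k}e^{-\beta V_R^2}$. So $\mathsf Z_R\le\max(\mathsf Z^*,\frac12\mathsf Z_R)$, which means $\mathsf Z_R\le\mathsf Z^*$. By continuity this holds for every $R$. Hence $\rho_V\le Ce^{-\beta V^2}$.

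By H\"older's inequality,
\[
\nu[f]\ge\frac{\big(\int|\xi-\xi_*|^2f_*\big)^2}{\int|\xi-\xi_*|^3f_*}\ge c\av\xi .
\]
One of $\xi'$ and $\xi_*'$ has speed at least $|\xi|/\sqrt2$. So \eqref{gain1} gives $Q^+(f,f)\le C\|f\|_\infty^{2/3}e^{-\beta|\xi|^2/3}$. It follows that
\[
f\le\max\big(Ae^{-|\xi|^2/A},\ C\|f\|_\infty^{2/3}e^{-\beta|\xi|^2/3}\big).
\]
This bounds $\|f\|_\infty$, and the proposition follows after renaming $\beta$. \qed

\subsection{Proof of Lemma \ref{profile}}

For the moment let $\delta=|U_+-U_-|$. M\'etivier and Zumbrun \cite{MZ} construct $F$ and compare it with the Chapman--Enskog approximation in the norms $\|M_0^{-s}\cdot\|_{L^2}$, for every $s\in[\frac12,1)$. Their estimates give, for each $\tau>0$,
\begin{equation}\label{MZ}
\begin{aligned}
\|\partial_x^i(F-M[U_\pm])\|_\tau&\le C\delta^{i+1}e^{-c\delta|x|}&&(\pm x\ge0,\ i\le2),\\
\|\partial_x^i(F-M_F)\|_\tau&\le C\delta^{i+2}e^{-c\delta|x|}&&(i\le1).
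\end{aligned}
\end{equation}
The Mach numbers of the end states differ from $1$ by at least $c\delta$. So the sonic point lies within $C/\delta$ of the origin used in \cite{MZ}, and our translation does not affect \eqref{MZ}.

\smallskip\noindent\emph{Pointwise bounds.}
By \eqref{MZ}, $\nu[F]=\nu[M_0]+O(\delta\av\xi)$. Any Maxwellian $M$ satisfies $M'M_*'\le CM$. So \eqref{gain2} and \eqref{MZ} give
\[
|Q^+(F,F)-Q^+(M_0,M_0)|\le C\delta e^{\tau|\xi|^2}M_0 .
\]
Since $\xi_1F_x+\nu[F]F=Q^+(F,F)$, the value $F(x,\xi)$ lies between the infimum and the supremum in $x$ of $Q^+(F,F)/\nu[F]$. This proves the second bound in \eqref{P1}.

Next, $F\ge0$. This is due to Liu and Yu \cite{LY}, and it can also be seen as follows. Let $M_i=e^{i\tau|\bar\xi|^2}M_0$ for $i=1,2$, and let $\mathsf z=\sup F^-/M_2$. Then $Q^+(F,F)\ge-C\mathsf z\,Q^+(M_1,M_2)$, and $Q^+(M_1,M_2)=o(\av\xi M_2)$ as $|\xi|\to\infty$. Since $F>0$ on a ball whose radius tends to infinity as $\delta\to0$, we get $\mathsf z\le\mathsf z/2$. So $\mathsf z=0$.

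For the lower bound we use the spreading argument of \cite{PW}. Let
\[
\tau_i=(i+2)^{-2},\qquad R_{i+1}^2=2(1-\tau_i)R_i^2,\qquad \mu_i=\inf\{F/M_0:x\in\R,\ |\bar\xi|\le R_i\},
\]
with $R_0\ge3$. Suppose $|\bar\xi|\le R_{i+1}$ and $|\bar\xi_*|\le1$. Then a fraction at least $\tau_i/2$ of the directions $\Omega$ give $|\bar\xi'|,|\bar\xi_*'|\le R_i$. Hence $\mu_{i+1}\ge c\tau_i\mu_i^2$, with an absolute constant $c$. For small $\delta$ we have $\mu_0\ge\frac12$. So $\ln(1/\mu_i)\le C2^i$, while $R_i^2\ge c2^iR_0^2$. Thus $F/M_0\ge\frac12e^{-C|\bar\xi|^2/R_0^2}$. Taking $R_0$ large proves \eqref{P1}.

\smallskip\noindent\emph{The derivative.}
The first bound in \eqref{P2} is contained in \eqref{MZ}. Write $M_F=M_0e^{z}$ with $z(x)\in\cN$, so that $z(0)=0$. Let $m=\av{z\varphi}$. By \eqref{MZ}, $F_x=z'M_0+O(\delta\eps)$. The conservation laws give $\int\xi_1\psi F_x\,d\xi=0$ for $\psi\in\cN$, and therefore $z_\perp'=O(\delta\eps)$. Hence
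\[
F_x=m'\varphi M_0+O(\delta\eps),\qquad z=m\varphi+O(\delta^2).
\]
The flux $\int\xi_1\varphi F\,d\xi$ is constant in $x$. Its two parts are
\[
\int\xi_1\varphi M_F\,d\xi=\frac\Gamma2m^2+O(\delta^3)
\]
and
\[
\int\xi_1\varphi\,(F-M_F)\,d\xi=-\int\hat\varphi\,Q(F,F)\,d\xi+O(\delta^3)=-\nu_0m'+O(\delta^3).
\]
Therefore $m'=k_0\big(m^2-m(\pm\infty)^2\big)+O(\delta^3)$, for either sign. Since $|m(+\infty)-m(-\infty)|$ is comparable to $\delta$, this equation shows that $m(-\infty)$ is positive and comparable to $\delta$. We now rename $m(-\infty)$ as $\delta$.

Comparison with Riccati equations, starting from $m(0)=0$, gives $m=-\delta\tanh(k_0\delta x)+O(\delta^2)$. Hence $m'+2\delta^2\omega(\delta x)=O(\delta^3)$. The same quantity is also $O(\eps)$. Taking the geometric mean of the two bounds, and decreasing $c$ in the definition of $\eps$, gives \eqref{P2}. \qed

\end{document}
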